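\documentclass[reqno,oneside,12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphcor}[alphthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{construction}[proposition]{Construction}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Orthogonal decompositions of $\mathrm{II}_1$ factors]{Orthogonal decompositions of $\mathrm{II}_1$ factors}
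\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{\\ {\bf 2020 Mathematics Subject Classification}: 46L10, 46L37, 81P45. \\ {\bf Key words and phrases:} orthogonal subalgebras, mutually unbiased bases, maximal abelian subalgebra, hyperfinite subfactor.}

\begin{abstract}
We solve the $\mathrm{II}_1$ factor version of the existence problem for complete sets of mutually unbiased bases: every separable $\mathrm{II}_1$ factor is the orthogonal sum, modulo the scalars, of a sequence of maximal abelian subalgebras. It is also the orthogonal sum of a sequence of irreducible hyperfinite subfactors. More generally, a finite family of pairwise orthogonal subalgebras can be completed by subalgebras of these two kinds if and only if each of its members has uniform infinite index. In particular, and in contrast with matrix algebras, every finite set of mutually unbiased maximal abelian subalgebras is part of a complete one.
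\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Two subalgebras of a finite von Neumann algebra are called orthogonal if their traceless parts are perpendicular for the trace. The notion goes back to Popa \cite{Po83}. In $M_n(\CC)$, pairwise orthogonal maximal abelian subalgebras (masas) are the same thing as mutually unbiased bases. There are at most $n+1$ of them, and this bound is attained exactly when they span $M_n(\CC)$. Such a complete set yields a decomposition of $\mathfrak{sl}_n(\CC)$ into orthogonal Cartan subalgebras \cite{BSTW}. Complete sets exist when $n$ is a prime power \cite{KKU, WF}, and the question for which $n$ the Lie algebra has an orthogonal decomposition became known as the Winnie-the-Pooh problem \cite{KT}. Even for prime powers the situation is rigid: $M_4(\CC)$ contains orthogonal triples of masas that cannot be completed \cite{BWB}.

The aim of this paper is to settle the existence problem and the completion problem for $\mathrm{II}_1$ factors. Some factors have an orthogonal decomposition for algebraic reasons, for instance because a free group is partitioned by its maximal cyclic subgroups. We know of no earlier result on such decompositions for general $\mathrm{II}_1$ factors, but two weaker questions have been studied.

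The first is Kadison's problem from 1967, which asks for an orthonormal basis of unitaries (see \cite{Ge}). It was solved for separable factors by He, Tang and Zhang \cite{HTZ}. The second concerns the subalgebras orthogonal to a given $N \subseteq M$ of uniform infinite index. Popa proved that every separable subalgebra of the ultrapower $M^\omega$ has a unitary conjugate orthogonal to $N^\omega$ \cite{Po19}. Inside $M$ itself, Bisch and C\'aceres recently proved, for subfactors $N$, that every positive contraction of $N$ is the expectation of a projection \cite{BC}. They leave open in \cite[\S 8]{BC} whether some diffuse subalgebra of $M$ is orthogonal to $N$, as a conjecture of Popa would imply.

Our main result shows that such subalgebras not only exist, but can be chosen so as to fill the whole complement of $N$, and that the same holds for several prescribed subalgebras at once. We write $L^2_0(N) = L^2(N) \ominus \CC 1$.

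\begin{alphthm}\label{th:A}
Let $M$ be a $\mathrm{II}_1$ factor with separable predual and let $N_1, \dots, N_r$, $r \geq 0$, be pairwise orthogonal von Neumann subalgebras. The following are equivalent.
\begin{enumerate}[(i),leftmargin=0.9cm]
\item Each $N_a$ has uniform infinite index in $M$.
\item Some diffuse subalgebra of $M$ is orthogonal to all the $N_a$.
\item For every set $I$ of positive integers there are subalgebras $B_1, B_2, \dots$ of $M$ such that $B_i$ is a masa for $i \in I$, $B_i$ is an irreducible hyperfinite $\mathrm{II}_1$ subfactor for $i \notin I$, and
\[L^2(M) = \CC 1 \oplus \bigoplus_{a=1}^r L^2_0(N_a) \oplus \bigoplus_{i=1}^\infty L^2_0(B_i)\]
is an orthogonal direct sum.
\end{enumerate}
\end{alphthm}

Abelian subalgebras always have uniform infinite index, so we obtain the following.

\begin{alphcor}\label{cor:B}
Every $\mathrm{II}_1$ factor with separable predual has a complete set of pairwise orthogonal masas, and every finite set of pairwise orthogonal masas is contained in a complete one.
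\end{alphcor}

The algebras $B_i$ are built simultaneously as limits of finite-dimensional ones. Enlarging a finite-dimensional algebra while keeping it \emph{almost} orthogonal to the others is easy. The difficulty is to remove the error by a small perturbation, and this is done by the next theorem. Here $P$ is the orthogonal projection onto $\bigoplus_a L^2_0(N_a)$.

\begin{alphthm}\label{th:C}
Let $N_1, \dots, N_r$, $r \geq 1$, be pairwise orthogonal subalgebras of uniform infinite index in a $\mathrm{II}_1$ factor $M$. Let $g_1, \dots, g_m$ be orthonormal traceless self-adjoint unitaries and put $\delta = (\sum_j \|Pg_j\|_2^2)^{1/2}$. Then there is a unitary $u \in M$ such that $P(ug_ju^*) = 0$ for all $j$ and
\[\|u - 1\|_2 \leq 20\,(mr)^{3/4}\,\delta^{1/2}.\]
\end{alphthm}

A first order correction cannot give this, because the linearized equations may have no solution (see Remark \ref{rk:exponent}). We use instead random perturbations whose first order effect is negligible, and choose them so that their second order effect decreases the error. This effect is described by a generator of the type introduced by Lindblad \cite{Li}. The strategy of building subalgebras by successive small modifications is due to Popa \cite{Po81, Po19}.

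The article is organized as follows. Section \ref{se:prelim} collects the definitions and the facts we need on uniform infinite index. Section \ref{se:exact} is devoted to the proof of Theorem \ref{th:C}. In Section \ref{se:construction} we give the construction that proves Theorem \ref{th:A}. Finally, Section \ref{se:examples} contains some consequences, together with examples that show the limits of the results.

\section{Preliminaries}\label{se:prelim}

In what follows $M$ is a $\mathrm{II}_1$ factor with trace $\tau$, and $\|x\|_2 = \tau(x^*x)^{1/2}$. Separability is not needed before \S\ref{ss:general}. A \emph{subalgebra} is a von Neumann subalgebra containing $1_M$, and a \emph{symmetry} is a self-adjoint unitary. We write $E_N$ for the trace preserving conditional expectation onto $N$, and $Z(N)$ for the center of $N$. The unitary group of $M$ is complete for $\|\cdot\|_2$, and
\begin{equation}\label{eq:conj}
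\|uxu^* - x\|_2 \leq 2\,\|x\|\,\|u - 1\|_2
\end{equation}
for every unitary $u$ and every $x \in M$. We refer to \cite{SS} for background.

\subsection{Orthogonal subalgebras}

\begin{definition}[\cite{Po83}]
Two subalgebras $A, B$ of $M$ are \emph{orthogonal} if $\tau(ab) = \tau(a)\tau(b)$ for all $a \in A$ and $b \in B$, that is, if $L^2_0(A) \perp L^2_0(B)$.
\end{definition}

A family of pairwise orthogonal subalgebras is \emph{complete}, or an \emph{orthogonal decomposition} of $M$, if its linear span is dense in $L^2(M)$.

\begin{example}
Subgroups of a group $G$ with trivial intersection generate orthogonal subalgebras of $L(G)$. In a non-abelian free group, each non-trivial element lies in exactly one maximal cyclic subgroup. These subgroups therefore give an orthogonal decomposition of the free group factor.
\end{example}

\subsection{Uniform infinite index}

Let $N$ be a subalgebra of $M$, let $e_N$ be the projection of $L^2(M)$ onto $L^2(N)$, and let $\langle M, e_N\rangle = (JNJ)'$ be the basic construction. Recall that $e_Nxe_N = E_N(x)e_N$ for $x \in M$, and that $\langle M, e_N\rangle$ carries a faithful normal semifinite trace with $\Tr(xe_Ny) = \tau(xy)$.

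\begin{definition}
The subalgebra $N$ has \emph{uniform infinite index} in $M$ if no non-zero vector of $L^2(\langle M, e_N\rangle, \Tr)$ commutes with $M$.
\end{definition}

Passing to spectral projections of $|\xi|$ for such a vector $\xi$, we see that an equivalent condition is that $M' \cap \langle M, e_N\rangle$ contains no non-zero projection of finite trace. In the language of \cite[Theorem 2.1]{Po06}, this means that $M$ does not intertwine into $N$. For a subfactor it means that $[pMp : Np] = \infty$ for every non-zero projection $p \in N' \cap M$. We will use neither of these last two reformulations.

\begin{lemma}\label{le:index}
A subalgebra $N$ has uniform infinite index in each of the following cases:
\begin{enumerate}[(i),leftmargin=0.9cm]
\item $N$ is of type $\mathrm{I}$, for instance abelian or finite-dimensional;
\item $N$ is an irreducible subfactor of infinite index;
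\item $N$ is orthogonal to a diffuse subalgebra.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $f \in M' \cap \langle M, e_N\rangle$ is a non-zero projection of finite trace.

(i) The algebra $f\langle M, e_N\rangle f$ is finite of type I, so it has a unital representation on some $\CC^n$. Composing with $x \mapsto xf$ gives a unital homomorphism $M \to M_n(\CC)$. This is impossible, because $M$ contains a unital copy of $M_{n+1}(\CC)$.

(ii) We have $M' \cap \langle M, e_N\rangle = J(N' \cap M)J = \CC 1$, so $f = 1$. But $\Tr(1) = [M:N] = \infty$.

(iii) Take a partition of unity $q_1, \dots, q_n$ in the diffuse subalgebra with $\tau(q_j) = 1/n$, and put $\xi = \sum_j q_je_Nq_j$. Since $E_N(q_j) = 1/n$, we have $\Tr(\xi^2) = \sum_j \tau(q_jE_N(q_j)) = 1/n$. As $f$ commutes with the $q_j$,
\[\Tr(fe_N) = \Tr(f\xi) \leq (\Tr(f)/n)^{1/2}.\]
Letting $n \to \infty$ gives $fe_N = 0$. Then $fxe_N = xfe_N = 0$ for all $x \in M$, so $f = 0$.
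\end{proof}

\begin{definition}
A finite non-empty family $\cN = (N_1, \dots, N_r)$ of subalgebras is \emph{admissible} if its members are pairwise orthogonal and have uniform infinite index.
\end{definition}

For an admissible family we write $E_a = E_{N_a}$ and
\[Px = \sum_{a=1}^r \big(E_a(x) - \tau(x)1\big).\]
This is the orthogonal projection onto $\bigoplus_a L^2_0(N_a)$. It maps $M$ into $M$, commutes with the adjoint, and satisfies $\|Px\|_2^2 \leq \sum_a \|E_a(x)\|_2^2$. We say that a subalgebra is \emph{orthogonal to $\cN$} if $P$ vanishes on it.

\subsection{Random unitaries}

All our random variables take finitely many values, and $\EE$ denotes their mean. The next lemma combines the argument of \cite[Theorem 2.1]{Po06} with Dixmier averaging. Note that if $D \subseteq M$ is finite-dimensional, then $D' \cap M$ is a finite direct sum of $\mathrm{II}_1$ factors, with center $Z(D)$.

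\begin{lemma}\label{le:random}
Let $\cN$ be admissible, let $D \subseteq M$ be a finite-dimensional subalgebra and put $Q = D' \cap M$. For every finite set $Y \subseteq M$ and every $\varepsilon > 0$ there is a random unitary $w \in Q$ such that
\begin{enumerate}[(a),leftmargin=0.9cm]
\item $w$ and $iw$ have the same distribution;
\item every value of $w$ satisfies $\|P(xwy)\|_2 < \varepsilon$ for all $x, y \in Y$;
\item $\|\EE(wyw^*) - E_{Z(D)}(y)\| < \varepsilon$ for all $y \in Y \cap Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $e_a = e_{N_a}$ and $H_a = L^2(\langle M, e_a\rangle, \Tr)$. We first show that no non-zero $\xi \in H_a$ commutes with $Q$. Let $e^s_{ij}$ be matrix units for the simple summands of $D$. Such a vector $\xi$ commutes with $Z(D)$, so $\zeta = e^s_{1i}\,\xi\, e^s_{j1}$ is non-zero for some $s, i, j$. Put $e = e^s_{11}$. Then $\zeta = e\zeta e$, and $\zeta$ commutes with $Qe = eMe$. Choose partial isometries $v_1 = e, v_2, \dots, v_n \in M$ with $v_l^*v_l \leq e$ and $\sum_l v_lv_l^* = 1$, and let $\zeta' = \sum_l v_l\zeta v_l^*$. For $x \in M$,
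\[x\zeta' = \sum_{k,l} v_k(v_k^*xv_l)\zeta v_l^* = \sum_{k,l} v_k\zeta(v_k^*xv_l)v_l^* = \zeta' x.\]
Since $e\zeta'e = \zeta \neq 0$, this contradicts uniform infinite index.

Now let $Y' \subseteq M$ be finite and consider in $\bigoplus_a H_a$ the vectors $\xi = (\sum_{y \in Y'} ye_ay^*)_a$ and $\eta = (\sum_{x \in Y'} x^*e_ax)_a$. For a unitary $w_0 \in Q$,
\begin{equation}\label{eq:pairing}
\langle w_0\xi w_0^*, \eta\rangle = \sum_a \sum_{x,y \in Y'} \|E_a(xw_0y)\|_2^2.
\end{equation}
The element of minimal norm in the closed convex hull of the vectors $w_0\xi w_0^*$ commutes with $Q$, so it is zero. Hence the infimum of \eqref{eq:pairing} over $w_0$ is zero.

By Dixmier's approximation theorem \cite[\S 8.3]{KR}, finitely many elements of $Q$ can be brought simultaneously as close in norm as we like to their center-valued traces, by one convex combination of unitary conjugations. So there is a random unitary $v \in Q$ that satisfies (c). Let $Y'$ consist of $Y$ and of all products $vy$, where $y \in Y$ and $v$ runs over its values. Choose $w_0$ such that \eqref{eq:pairing} is less than $\varepsilon^2$. Then $w = \lambda w_0v$, where $\lambda$ is a uniformly distributed fourth root of unity independent of $v$, satisfies (a), (b) and (c).
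\end{proof}

\section{Exact orthogonalization}\label{se:exact}

In this section we fix an admissible family $\cN$ with $r$ members and an integer $m \geq 1$, and we put $\kappa = mr$. A \emph{frame} is an $m$-tuple $g = (g_1, \dots, g_m)$ of orthonormal traceless symmetries. Its \emph{error} is
\[\delta(g) = \Big(\sum_j \|Pg_j\|_2^2\Big)^{1/2} \leq \sqrt m.\]
A unitary conjugate of a frame is again a frame.

\subsection{Random perturbations}

For positive elements $\alpha, \gamma \in M$, define linear maps on $M$ by
\[\Psi(y) = \tau(\gamma y)\alpha + \tau(\alpha y)\gamma, \qquad \cL(y) = \Psi(y) - \tfrac12\big(\Psi(1)y + y\Psi(1)\big).\]

\begin{lemma}\label{le:noise}
Let $\alpha, \gamma \in M$ be positive, let $Y \subseteq M$ be finite and let $\varepsilon > 0$. There is a random self-adjoint $X \in M$, with the same distribution as $-X$ and with $\|X\| \leq 2\|\alpha\|^{1/2}\|\gamma\|^{1/2}$, such that for all $y, z \in Y$
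\[\|P([X,y])\|_2 \leq \varepsilon \qquad\text{and}\qquad \big|\EE\,\tau(zXyX) - \tau(z\Psi(y))\big| \leq \varepsilon.\]
\end{lemma}

\begin{proof}
Put $a = \alpha^{1/2}$, $b = \gamma^{1/2}$ and $X = awb + bw^*a$. Here $w$ is given by Lemma \ref{le:random} for $D = \CC 1$, a sufficiently large finite set and a sufficiently small tolerance. By property (a), $X$ and $-X$ have the same distribution. The commutator $[X,y]$ is a sum of four terms, each of which is of the form $x'wy'$ or is the adjoint of such a term, with $x', y'$ independent of $w$. So the first estimate follows from (b).

By (a) again, the terms of $XyX$ that contain $w$ twice or $w^*$ twice have mean zero. Therefore
\[\EE\,\tau(zXyX) = \tau\big(aza\;\EE(w\,byb\,w^*)\big) + \tau\big(aya\;\EE(w\,bzb\,w^*)\big).\]
By (c), this is as close as we like to $\tau(\alpha z)\tau(\gamma y) + \tau(\alpha y)\tau(\gamma z) = \tau(z\Psi(y))$.
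\end{proof}

\subsection{The choice of the drift}

The following computation is the heart of the proof. It provides maps $\cL$ that decrease the squared error at a rate $\delta^2$, while the size of the corresponding perturbations is only of order $\delta$.

\begin{proposition}\label{pr:drift}
Let $g$ be a frame with $\delta = \delta(g) > 0$, and put $z_j = Pg_j$. There are $2\kappa$ pairs $(\alpha_\iota, \gamma_\iota)$ of positive elements, with $\|\alpha_\iota\| \leq 2m\sqrt r + 1$ and $\|\gamma_\iota\| \leq 2$, whose associated maps satisfy
\begin{align}
\sum_\iota \tau(\Psi_\iota(1)) &\leq 12\,\kappa^{3/2}\,\delta, \label{eq:cost}\\
\sum_\iota \sum_j \tau\big(z_j\,\cL_\iota(g_j)\big) &\leq -\delta^2. \label{eq:gain}
\end{align}
\end{proposition}

\begin{proof}
Put $z_j^a = E_a(g_j)$. These are traceless self-adjoint contractions, $z_j = \sum_a z_j^a$, and $\delta^2 = \sum_{j,a}\|z_j^a\|_2^2$. By the Cauchy--Schwarz inequality,
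\begin{equation}\label{eq:c}
\sum_{j,a}\|z_j^a\|_2 \leq \frac c2, \qquad\text{where } c = 2\sqrt\kappa\,\delta.
\end{equation}
The indices are the triples $\iota = (k, a, \pm)$ with $1 \leq k \leq m$ and $1 \leq a \leq r$. Fix $k$ and $a$, and define by functional calculus in $N_a$
\[y = z_k^a, \qquad \sigma = (|y| - c)_+, \qquad \rho = c + \sigma = \max(|y|, c).\]
We take
\[\alpha_\pm = \rho \pm y, \qquad \gamma_\pm = 1 \mp g_k.\]
These elements are positive, and the norm bounds hold because $c \leq 2m\sqrt r$.

We have $\tau(\alpha_\pm) = \tau(\rho)$ and $\tau(\gamma_\pm) = 1$, so
\[\tau(\Psi_+(1)) + \tau(\Psi_-(1)) = 4\tau(\rho) \leq 4(c + \|y\|_2).\]
Summing over $k$ and $a$ gives at most $4(\kappa c + c/2) \leq 12\kappa^{3/2}\delta$, which is \eqref{eq:cost}.

Since $g$ is a frame, $\tau(\gamma_\pm g_j) = \mp\tau(g_kg_j)$, and $\tau(g_kg_j)$ is $1$ for $j = k$ and $0$ otherwise. Moreover $\Psi_+(1) + \Psi_-(1) = 2\rho + 2\tau(\rho)1$. Hence
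\[(\cL_+ + \cL_-)(g_j) = -2\tau(g_kg_j)\,y + 2\tau(\rho g_j)1 - 2\tau(yg_j)\,g_k - (\rho g_j + g_j\rho) - 2\tau(\rho)\,g_j.\]
Multiply by $z_j$, take the trace and sum over $j$. Call the result $S_{k,a}$. We have $\tau(z_j) = 0$, $\tau(z_ky) = \|y\|_2^2$, $\tau(yg_j) = \tau(z_k^az_j^a)$ and $\tau(z_jg_k) = \tau(z_jz_k)$. The last term contributes $-2\tau(\rho)\delta^2 \leq 0$. Thus
\begin{equation}\label{eq:Ska}
S_{k,a} \leq -2\|y\|_2^2 - 2\sum_j \tau(z_k^az_j^a)\,\tau(z_jz_k) - 2\sum_j \re\tau(z_j\rho g_j).
\end{equation}

To estimate the last sum, note that $z_j^a\sigma \in N_a$, so
\[\tau(z_j\rho g_j) = c\,\|z_j\|_2^2 + \tau(z_j^a\sigma z_j^a) + \sum_{b \neq a}\tau(z_j^b\sigma g_j).\]
The first two terms are non-negative. Let $p$ be the support projection of $\sigma$. Then $\tau(p) \leq \|y\|_2^2/c^2$ by Chebyshev's inequality. For $b \neq a$, the orthogonality of $N_a$ and $N_b$ gives
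\[\|z_j^b\sigma\|_2^2 = \tau\big((z_j^b)^2\sigma^2\big) = \|z_j^b\|_2^2\,\|\sigma\|_2^2 \leq \|z_j^b\|_2^2\,\|y\|_2^2.\]
Consequently
\[|\tau(z_j^b\sigma g_j)| = |\tau(z_j^b\sigma\, pg_j)| \leq \|z_j^b\sigma\|_2\,\tau(p)^{1/2} \leq \|z_j^b\|_2\,\|y\|_2^2/c.\]
By \eqref{eq:c}, it follows that $-2\sum_j \re\tau(z_j\rho g_j) \leq \|y\|_2^2$.

Insert this in \eqref{eq:Ska} and sum over $k$ and $a$. Since $\sum_a \tau(z_k^az_j^a) = \tau(z_kz_j)$ is real, we obtain
\[\sum_{k,a} S_{k,a} \leq -\delta^2 - 2\sum_{j,k}\tau(z_jz_k)^2 \leq -\delta^2. \qedhere\]
\end{proof}

\subsection{Removing the error}

\begin{lemma}\label{le:halving}
Let $g$ be a frame with $\delta = \delta(g) > 0$, and put $\Lambda = 32\kappa^{3/2}$. There is a unitary $u \in M$ with $\delta(ugu^*) \leq \delta/2$ and $\|u - 1\|_2^2 \leq \Lambda\delta$.
\end{lemma}

\begin{proof}
For a unitary $u$, put $\Delta(u) = \delta(ugu^*)$ and
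\[\Phi(u) = \|u - 1\|_2^2 + \frac\Lambda\delta\,\Delta(u)^2.\]
Let $\mathcal U$ be the set of unitaries with $\Phi(u) \leq \Phi(1) = \Lambda\delta$. Every $u \in \mathcal U$ satisfies $\|u-1\|_2^2 \leq \Lambda\delta$ and $\Delta(u) \leq \delta$. Suppose that the lemma fails, so that $\Delta(u) > \delta/2$ on $\mathcal U$. We will show that $\Phi$ can be decreased at every point of $\mathcal U$ by a fixed positive amount. This is absurd, because $\Phi \geq 0$.

Let $u \in \mathcal U$ and $0 < \varepsilon \leq 1$, and write $h_j = ug_ju^*$ and $z_j = Ph_j$. Apply Proposition \ref{pr:drift} to the frame $h$. Choose $\iota$ uniformly at random, and then $X$ according to Lemma \ref{le:noise} for $(\alpha_\iota, \gamma_\iota)$, with $Y = \{1, h_j, z_j, h_jz_j, z_jh_j : 1 \leq j \leq m\}$. The norm of $X$ is bounded in terms of $m$ and $r$ only. For $0 < \theta \leq 1$ we have
\[e^{i\theta X}h_je^{-i\theta X} = h_j + i\theta[X,h_j] - \tfrac{\theta^2}{2}[X,[X,h_j]] + O(\theta^3)\]
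in norm. In the following two expansions the terms linear in $X$ have mean zero, so there is a constant $K = K(m,r) > 0$ such that
\begin{align*}
\EE\,\|e^{i\theta X}u - 1\|_2^2 &\leq \|u-1\|_2^2 + \theta^2\,\EE\,\tau(X^2) + K\theta^3,\\
\EE\,\Delta(e^{i\theta X}u)^2 &\leq \Delta(u)^2 + \theta^2\sum_j\EE\Big(\|P([X,h_j])\|_2^2 - \tau\big(z_j[X,[X,h_j]]\big)\Big) + K\theta^3.
\end{align*}
For the first one we used $\|v - 1\|_2^2 = 2 - 2\re\tau(v)$ for unitaries $v$, and $|\tau(X^2u)| \leq \tau(X^2)$.

By Lemma \ref{le:noise} and \eqref{eq:cost}, $\EE\,\tau(X^2) \leq 6\sqrt\kappa\,\Delta(u) + \varepsilon$. Furthermore,
\[-[X,[X,h_j]] = 2Xh_jX - X^2h_j - h_jX^2.\]
So for fixed $\iota$, the mean of $-\tau(z_j[X,[X,h_j]])$ is within $4\varepsilon$ of $2\tau(z_j\cL_\iota(h_j))$. By \eqref{eq:gain}, the coefficient of $\theta^2$ in the second expansion is at most $-\Delta(u)^2/\kappa + 5m\varepsilon$. Using $\delta/2 < \Delta(u) \leq \delta$ and the value of $\Lambda$, we get
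\[\EE\,\Phi(e^{i\theta X}u) - \Phi(u) \leq \theta^2\Big(6\sqrt\kappa\,\delta - 8\sqrt\kappa\,\delta + \varepsilon + \frac{5m\Lambda\varepsilon}{\delta}\Big) + K\Big(1 + \frac\Lambda\delta\Big)\theta^3.\]
Choose $\varepsilon$ so that the coefficient of $\theta^2$ is at most $-\delta$. Then choose $\theta$ so that the right-hand side is at most $-\delta\theta^2/2$. Both choices depend only on $m$, $r$ and $\delta$. Some value of $X$ therefore satisfies $\Phi(e^{i\theta X}u) \leq \Phi(u) - \delta\theta^2/2$, as we wanted.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
Applying Lemma \ref{le:halving} repeatedly, we find unitaries $u_0, u_1, \dots$ such that $\|u_n - 1\|_2^2 \leq 2^{-n}\Lambda\delta$ and the conjugate of $g$ by $u_n\cdots u_0$ has error at most $2^{-n-1}\delta$. (Once the error vanishes, we take $u_n = 1$.) The products $u_n \cdots u_0$ converge in $\|\cdot\|_2$ to a unitary $u$. By \eqref{eq:conj}, $\delta(ugu^*) = 0$, and
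\[\|u - 1\|_2 \leq \frac{(\Lambda\delta)^{1/2}}{1 - 2^{-1/2}} \leq 20\,\kappa^{3/4}\delta^{1/2}. \qedhere\]
\end{proof}

\section{Construction of orthogonal decompositions}\label{se:construction}

\subsection{Blocks and their refinement}

\begin{definition}
A \emph{block of abelian type} is an abelian subalgebra of $M$ spanned by $2^k$ orthogonal projections of trace $2^{-k}$. A \emph{block of matrix type} is a subalgebra isomorphic to $M_{2^k}(\CC)$. In both cases $k \geq 0$, so that $\CC 1$ is a block of either type.
\end{definition}

A block $B$ has an orthonormal basis $1, g_1, \dots, g_m$ of symmetries, given by Walsh functions or by tensor products of Pauli matrices. Given an admissible family $\cN$, we put $\delta(B) = \delta(g)$. This is the Hilbert--Schmidt norm of $P$ on $L^2(B)$, so it does not depend on the basis. By Theorem \ref{th:C}, a block of given dimension with small $\delta(B)$ becomes orthogonal to $\cN$ after conjugation by a unitary close to $1$.

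To control the relative commutants of the limit algebras, we define for a finite-dimensional subalgebra $D$ and $x \in M$
\[x_D = E_{D' \cap M}(x) - E_{Z(D)}(x), \qquad d(D,x) = \|x_D\|_2.\]
Thus $d(D,x)$ is the distance from $E_{D' \cap M}(x)$ to $Z(D)$. The map $x \mapsto x_D$ is an orthogonal projection, and $d(uDu^*, x) = d(D, u^*xu)$. So by \eqref{eq:conj},
\begin{equation}\label{eq:dlip}
d(uDu^*, x) \leq d(D,x) + 2\,\|x\|\,\|u-1\|_2.
\end{equation}

\begin{lemma}\label{le:symmetry}
Let $\cN$ be admissible and let $D \subseteq M$ be a finite-dimensional subalgebra. Let $z \in D' \cap M$ be a symmetry with $E_{Z(D)}(z) = 0$, let $x \in M$ and let $\varepsilon > 0$. There is a symmetry $t \in D' \cap M$ with $tz = -zt$ such that
\begin{enumerate}[(i),leftmargin=0.9cm]
\item $\|P(bt)\|_2 \leq \varepsilon\|b\|_2$ for all $b \in D + Dz$;
\item $d(F, x)^2 \leq \frac12 d(D,x)^2 + \varepsilon$ for every finite-dimensional subalgebra $F$ that contains $D$ and $t$ and satisfies $Z(D) \subseteq Z(F)$.
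\end{enumerate}
\end{lemma}

Such a symmetry $z$ always exists. Note also that $\tau(bt) = 0$ for all $b \in D$, since conjugation by $z$ changes the sign of $bt$.

\begin{proof}
Put $Q = D' \cap M$ and $Z = Z(D)$. The projections $e_{11} = (1+z)/2$ and $e_{22} = (1-z)/2$ have the same center-valued trace in $Q$, so they are part of a system of matrix units $(e_{kl})_{k,l=1,2}$ in $Q$. Let $D_1 \cong D \otimes M_2(\CC)$ be generated by $D$ and the $e_{kl}$. Its center is $Z$. Put $Q_1 = D_1' \cap M$ and write $x_D = \sum_{k,l} e_{kl}x_{kl}$ with $x_{kl} \in Q_1$.

Let $w \in Q_1$ be given by Lemma \ref{le:random} for $D_1$, a sufficiently large finite set and a sufficiently small tolerance. Put
\[t = e_{21}w + e_{12}w^*.\]
This is a symmetry in $Q$ that anticommutes with $z$. We have $bt = be_{21}w + (we_{21}b^*)^*$ for $b \in D + Dz$. Applying property (b) to a basis of this space, we see that (i) holds for every value of $w$.

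Next,
\[t\,x_D\,t = e_{22}\,wx_{11}w^* + e_{11}\,w^*x_{22}w + e_{21}\,wx_{12}w + e_{12}\,w^*x_{21}w^*.\]
The last two terms have mean zero by (a). Hence $\EE\,\tau(x_D^*\,tx_Dt) = \re\,\EE\,\tau(x_{22}^*\,wx_{11}w^*)$. By (c), this is as close as we like to $\re\tau(x_{22}^*E_Z(x_{11}))$. Now $E_Z(x_D) = 0$ means that $E_Z(x_{22}) = -E_Z(x_{11})$, so the latter number is $-\|E_Z(x_{11})\|_2^2 \leq 0$. Therefore some value of $w$ satisfies
\[\big\|\tfrac12(x_D + tx_Dt)\big\|_2^2 = \tfrac12\|x_D\|_2^2 + \tfrac12\tau(x_D^*\,tx_Dt) \leq \tfrac12\|x_D\|_2^2 + \varepsilon.\]
Fix this value. If $F$ is as in (ii), then
\[E_{F' \cap M}(x) = E_{F' \cap M}\big(\tfrac12(x_D + tx_Dt)\big) + E_Z(x),\]
and the last term lies in $Z(F)$. This proves (ii).
\end{proof}

\begin{proposition}\label{pr:refine}
Let $\cN$ be admissible and let $B$ be a block of a given type that is orthogonal to $\cN$. Let $x \in M$ and $\varepsilon > 0$. There are a block $B^+ \supsetneq B$ of the same type and a unitary $u \in M$ such that
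\[d(B^+, x) < \varepsilon, \qquad \|u - 1\|_2 < \varepsilon, \qquad uB^+u^* \text{ is orthogonal to } \cN.\]
\end{proposition}

\begin{proof}
We claim that for every $\eta > 0$, every block $A$ is contained in a block $A_1$ of the same type and of two or four times the dimension, with
\[\delta(A_1)^2 \leq \delta(A)^2 + \eta, \qquad d(A_1, x)^2 \leq \tfrac12 d(A,x)^2 + \eta.\]
Let $g$ run over an orthonormal basis of symmetries of $A$ that contains $1$.

In the abelian case, apply Lemma \ref{le:symmetry} to $D = A$ and any $z$, and let $A_1 = A + At$. The symmetry $t$ splits each minimal projection of $A$ into two of equal trace, and $A_1$ has the orthonormal basis $\{g, gt\}$.

In the matrix case, a first application of the lemma gives a traceless symmetry $z \in A' \cap M$ for which all $P(gz)$ are small. Apply the lemma again with this $z$, and let $A_1 \cong A \otimes M_2(\CC)$ be generated by $A$, $z$ and $t$. It has the orthonormal basis $\{g, gz, gt, igzt\}$. In both cases the claim follows from (i) and (ii), for a small enough tolerance.

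Choose $L \geq 1$ with $2^{-L}\|x\|_2^2 < \varepsilon^2/2$, and apply the claim $L$ times, starting from $B$. The resulting block $B^+$ satisfies $\delta(B^+)^2 \leq L\eta$ and $d(B^+,x)^2 < \varepsilon^2/2 + 2\eta$. Its dimension is at most $4^L\dim B$, whatever $\eta$ is. For small $\eta$, Theorem \ref{th:C} provides $u$.
\end{proof}

\subsection{Adding new blocks}

We now show that a given element can be approximated by adding blocks to an admissible family.

\begin{lemma}\label{le:capture}
Let $\cN$ be admissible and let $x \in M$ be non-zero and self-adjoint, with $\tau(x) = 0$ and $Px = 0$. There is a block $B$ of any prescribed type and of dimension at most $4$, orthogonal to $\cN$, such that
\[\|E_B(x)\|_2 \geq \frac{\|x\|_2^2}{2\|x\|}.\]
\end{lemma}

\begin{proof}
We may assume that $\|x\| = 1$. Let $0 < \eta < 1$ and choose $L \geq 1$ with $2^{1-L} \leq \eta$. By functional calculus there is a self-adjoint $y$ with $\|x - y\| \leq \eta$ whose spectrum lies in $2^{1-L}\mathbb Z \cap [-1,1]$. Let $D_0$ be the algebra generated by $y$ and $1$. Lemma \ref{le:symmetry} gives abelian algebras $D_l = D_{l-1} + D_{l-1}t_l$, for $1 \leq l \leq L$, such that $\|P(bt_l)\|_2 \leq \eta\|b\|_2/L$ for $b \in D_{l-1}$.

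Each minimal projection of $D_0$ splits in $D_L$ into $2^L$ minimal projections of equal trace, and each eigenvalue of $y$ is an average of $2^L$ signs. So there is a symmetry $s_0 \in D_L$ with $E_{D_0}(s_0) = y$. We have $E_{D_l}(s_0) - E_{D_{l-1}}(s_0) = b_lt_l$ with $b_l \in D_{l-1}$ and $\|b_l\|_2 \leq 1$. Hence $\|P(s_0 - y)\|_2 \leq \eta$, and since $\tau(s_0y) = \|y\|_2^2$,
\[\|Ps_0\|_2 \leq 2\eta, \qquad |\tau(s_0)| \leq \eta, \qquad \big|\tau(s_0x) - \|x\|_2^2\big| \leq 3\eta.\]
Changing the sign of $s_0$ on a subprojection of trace $|\tau(s_0)|/2$ of its larger spectral projection, we obtain a traceless symmetry $s$ with $\|s - s_0\|_2^2 \leq 2\eta$.

In the abelian case, let $B_0 = \CC 1 + \CC s$. In the matrix case, let $B_0$ be spanned by $1, s, t, ist$, where $t$ is given by Lemma \ref{le:symmetry} for $D = \CC 1$, $z = s$ and $\varepsilon = \eta$. As $\eta \to 0$, we have $\delta(B_0) \to 0$ and $\tau(sx) \to \|x\|_2^2$. Theorem \ref{th:C} gives unitaries $u$, with $\|u - 1\|_2 \to 0$, such that $B = uB_0u^*$ is orthogonal to $\cN$. For small $\eta$,
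\[\|E_B(x)\|_2 \geq \tau(usu^*x) \geq \tfrac12\|x\|_2^2. \qedhere\]
\end{proof}

The next proof is a greedy argument, in the spirit of the construction of bases of symmetries in \cite{HTZ}.

\begin{proposition}\label{pr:greedy}
Let $\cN = (N_1, \dots, N_r)$ be admissible, let $x \in M$ be self-adjoint and let $\varepsilon > 0$. Prescribe a sequence of types. Then there are $k \geq 0$ and blocks $A_1, \dots, A_k$ of the first $k$ of these types such that $(N_1, \dots, N_r, A_1, \dots, A_k)$ is admissible and its linear span contains an element $y$ with $\|x - y\|_2 < \varepsilon$.
\end{proposition}

\begin{proof}
Put $x_0 = x - \tau(x)1 - Px$. Suppose that $A_1, \dots, A_k$ have been chosen, and that $x_k \in M$ is the component of $x$ perpendicular to the span of the enlarged family. This family is admissible by Lemma \ref{le:index}(i). If $\|x_k\|_2 < \varepsilon$, we stop. Otherwise we apply Lemma \ref{le:capture} to the enlarged family and $x_k$ to obtain $A_{k+1}$. We then have $x_{k+1} = x_k - E_{A_{k+1}}(x_k)$. Put $c_k = \|E_{A_{k+1}}(x_k)\|_2$.

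Suppose that the process never stops. By orthogonality, $\sum_k c_k^2 \leq \|x_0\|_2^2$. On a block of dimension at most $4$ we have $\|\cdot\| \leq 2\|\cdot\|_2$, so
\[\|x_k\| \leq \|x_0\| + 2\sum_{l<k}c_l \leq \|x_0\| + 2\sqrt k\,\|x_0\|_2.\]
Lemma \ref{le:capture} now gives $c_k \geq \varepsilon^2/(2\|x_0\| + 4\sqrt k\,\|x_0\|_2)$. Hence $\sum_k c_k^2 = \infty$, a contradiction.
\end{proof}

\subsection{The general construction}\label{ss:general}

From now on $M$ has separable predual. Fix an admissible family $(N_1, \dots, N_r)$ and a set $I$ of positive integers. We give the index $i$ the abelian type if $i \in I$, and the matrix type otherwise.

Let $S$ be a countable $\|\cdot\|_2$-dense set of self-adjoint contractions of $M$. Let $(i_n, x_n)_{n \geq 1}$ be a sequence in which every pair $(i,x)$, with $i \geq 1$ and $x \in S$, occurs infinitely often.

\begin{construction}\label{construction}
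For $n \geq 0$ we define blocks $B_i^n$, $i \geq 1$, of the type of $i$. For each $n$, almost all of them are equal to $\CC 1$, and together with $N_1, \dots, N_r$ they are pairwise orthogonal. We start with $B_i^0 = \CC 1$. Step $n \geq 1$ produces the blocks $B_i^n$, unitaries $u_i^n$ and a number $R_n \geq 0$, as follows.
\begin{itemize}[leftmargin=0.8cm]
\item Put $\varepsilon_n = 2^{-n}(1 + R_1 + \dots + R_{n-1})^{-1}$.
\item Apply Proposition \ref{pr:refine} to $B_{i_n}^{n-1}$, $x_n$ and $\varepsilon_n$. The admissible family consists of the $N_a$ and the other non-trivial blocks. Put $u_{i_n}^n = u$ and $B_{i_n}^n = uB^+u^*$. For $i \neq i_n$, put $u_i^n = 1$.
\item Apply Proposition \ref{pr:greedy} to $x_n$, with tolerance $2^{-n}$. The admissible family consists of the $N_a$ and all the present non-trivial blocks. The new blocks take the places of the first blocks that are still equal to $\CC 1$, with the corresponding types. All other blocks stay as they are. This defines $B_i^n$ for all $i$.
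\item We now have $a_n \in N_1 + \dots + N_r$ and finitely many non-zero $b_{n,i} \in B_i^n$ with $\|x_n - a_n - \sum_i b_{n,i}\|_2 < 2^{-n}$. Put $R_n = \sum_i\|b_{n,i}\|$.
\end{itemize}
\end{construction}

By construction and \eqref{eq:dlip},
\begin{equation}\label{eq:step}
u_i^nB_i^{n-1}(u_i^n)^* \subseteq B_i^n, \qquad \|u_i^n - 1\|_2 < \varepsilon_n, \qquad d(B_{i_n}^n, x_n) < 3\varepsilon_n.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:A}]
The algebras $B_i$ in (iii) are diffuse, so (iii) implies (ii). By Lemma \ref{le:index}(iii), (ii) implies (i).

Assume (i). If $r = 0$, we add $\CC 1$ to the family. Carry out Construction \ref{construction}. For $n \geq 1$, the products $u_i^l \cdots u_i^{n+1}$ converge in $\|\cdot\|_2$, as $l \to \infty$, to a unitary $U_i^n$ with
\begin{equation}\label{eq:tail}
\|U_i^n - 1\|_2 \leq \sum_{l>n}\varepsilon_l \leq \frac{2^{-n}}{1 + R_n}.
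\end{equation}
Put $C_i^n = U_i^nB_i^n(U_i^n)^*$. Since $U_i^n = U_i^{n+1}u_i^{n+1}$, it follows from \eqref{eq:step} that $C_i^n \subseteq C_i^{n+1}$. Let $B_i$ be the von Neumann algebra generated by $\bigcup_n C_i^n$.

\emph{Orthogonality.} Let $b \in C_i^n$ be traceless. For $l \geq n$, the element $(U_i^l)^*bU_i^l$ is a traceless element of $B_i^l$. By \eqref{eq:conj} and \eqref{eq:tail}, it tends to $b$ in $\|\cdot\|_2$. For each $l$, the blocks $B_i^l$ are orthogonal to each other and to the $N_a$. Hence $b$ is perpendicular to each $N_a$ and to each $C_j^n$ with $j \neq i$. So the $B_i$ are orthogonal to each other and to the $N_a$.

\emph{Completeness.} The element $a_n + \sum_i U_i^nb_{n,i}(U_i^n)^*$ lies in the span of the $N_a$ and the $B_i$. By \eqref{eq:conj} and \eqref{eq:tail}, its distance to $x_n$ is at most $3 \cdot 2^{-n}$. Each $x \in S$ equals $x_n$ for infinitely many $n$, so the span is dense in $L^2(M)$.

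\emph{Relative commutants.} Fix $i$ and $x \in S$. For the infinitely many $n$ with $(i_n, x_n) = (i,x)$, we have $d(C_i^n, x) \leq 5 \cdot 2^{-n}$ by \eqref{eq:dlip}, \eqref{eq:step} and \eqref{eq:tail}. The algebras $(C_i^n)' \cap M$ decrease to $B_i' \cap M$, so $E_{(C_i^n)' \cap M}(x) \to E_{B_i' \cap M}(x)$ in $\|\cdot\|_2$. Therefore $E_{B_i' \cap M}(x)$ is a $\|\cdot\|_2$-limit of elements of $\bigcup_n Z(C_i^n)$.

If $i \in I$, this gives $B_i' \cap M = B_i$, so $B_i$ is a masa. If $i \notin I$, it gives $B_i' \cap M = \CC 1$. In that case $B_i$ is generated by an increasing sequence of matrix algebras of unbounded dimension, so it is an irreducible hyperfinite $\mathrm{II}_1$ subfactor. This proves (iii).
\end{proof}

Corollary \ref{cor:B} follows from Lemma \ref{le:index}(i), by taking for $I$ the set of all positive integers.

\section{Consequences and examples}\label{se:examples}

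The hypothesis on the index is often automatic.

\begin{corollary}\label{cor:two}
Every finite family of pairwise orthogonal subalgebras of $M$ with at least two diffuse members can be completed by infinitely many masas. In particular, such a family is never complete itself.
\end{corollary}

\begin{proof}
Each member is orthogonal to a diffuse subalgebra, so Lemma \ref{le:index}(iii) and Theorem \ref{th:A} apply.
\end{proof}

Recall that a unitary $v$ is a \emph{Haar unitary} if $\tau(v^k) = 0$ for all $k \neq 0$. The following refines the solution of Kadison's problem in the separable case.

\begin{corollary}
There are Haar unitaries $v_1, v_2, \dots \in M$, each generating a masa, such that $\{1\} \cup \{v_i^k : i \geq 1,\ k \in \mathbb Z \setminus \{0\}\}$ is an orthonormal basis of $L^2(M)$.
\end{corollary}

\begin{proof}
A diffuse abelian algebra with separable predual is isomorphic, with its trace, to $L^\infty(\mathbb T)$ with Haar measure. Apply this to the masas of Theorem \ref{th:A} with $r = 0$.
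\end{proof}

\begin{example}
Let $M = L^\infty(X) \rtimes \Gamma$ for a free ergodic measure preserving action of a countably infinite group on a standard probability space. The subalgebras $L^\infty(X)$ and $L(\Gamma)$ are diffuse and orthogonal. By Corollary \ref{cor:two}, they are part of an orthogonal decomposition whose other members are masas. Similarly, by Lemma \ref{le:index}(ii), every irreducible subfactor of infinite index is part of a decomposition whose other members are irreducible hyperfinite subfactors.
\end{example}

We end with three observations which show that the results cannot be improved in certain directions.

\begin{example}
Infinite families cannot always be completed by masas. Apply Theorem \ref{th:A} to $N_1 = \CC 1 + \CC s$, where $s$ is a traceless symmetry, with all $B_i$ masas. The family $(B_i)_{i \geq 1}$ is not complete. Yet every subalgebra orthogonal to all its members is contained in $N_1$, so no masa can be added to it.
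\end{example}

\begin{remark}
In a matrix algebra all masas are unitarily conjugate. In Corollary \ref{cor:B} one cannot ask for conjugates of a given masa, because a Cartan subalgebra $A$ is never orthogonal to a conjugate $uAu^*$. Indeed, the unitaries normalizing $A$ span a dense subspace of $L^2(M)$, so $E_A(uv^*) \neq 0$ for one of them, say $v$. If $A$ and $uAu^*$ were orthogonal, then a partition of unity $q_1, \dots, q_n$ in $A$ with equal traces would give
\[\|E_A(uv^*)\|_2^2 \leq \sum_j\|q_juv^*q_j\|_2^2 = \sum_j \tau\big(q_j\, u(v^*q_jv)u^*\big) = \frac1n\]
for every $n$, which is absurd.
\end{remark}

\begin{remark}\label{rk:exponent}
The exponent $1/2$ in Theorem \ref{th:C} is optimal, already for $m = r = 1$. Let $g$ and $h$ be commuting traceless symmetries with $\tau(gh) = \delta > 0$, and let $N_1 = \CC 1 + \CC h$. Then $Pg = \delta h$, and $\tau([X,g]h) = 0$ for all $X \in M$. So no perturbation changes the error to first order.

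Suppose that $g' = ugu^*$ satisfies $Pg' = 0$. Since $h$ commutes with $g$ and $\frac12(g' + gg'g) - g = -\frac12 g(g - g')^2$, we find
\[\delta = |\tau((g' - g)h)| = \tfrac12\big|\tau\big(g(g-g')^2h\big)\big| \leq \tfrac12\|g - g'\|_2^2 \leq 2\|u-1\|_2^2.\]
\end{remark}

\end{document}
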